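\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Minimality and unique ergodicity for arbitrary subgroup actions}
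\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1972 Furstenberg asked whether a subgroup of a Lie group $G$ which acts minimally on $G/\Gamma$ must act uniquely ergodically. Mozes and Weiss proved this for algebraic subgroups of semisimple groups. We consider arbitrary subgroups. For Zariski dense lattices we show that every ergodic invariant measure comes from a quotient on which the subgroup is essentially abelian. This gives a positive answer for all subgroups acting on $SL_n(\R)/SL_n(\Z)$, and for all subgroups of semisimple groups of real rank at most two without compact factors. In higher rank one family of essentially abelian actions is left open.

On the other hand, we show that the answer is negative for cocompact lattices in compactly generated locally compact groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that a group $H$ acts by homeomorphisms on a locally compact metrizable space $X$. The action is {\it minimal} if all orbits are dense. It is {\it uniquely ergodic} if there is exactly one invariant Borel probability measure. The extreme invariant probability measures are called {\it ergodic}. A discrete subgroup $\Gamma$ of a locally compact group $G$ is a {\it lattice} if $X=G/\Gamma$ carries a $G$-invariant probability measure, the {\it Haar measure}. When $G$ is a connected Lie group, $\Gamma$ is {\it Zariski dense} if $\Ad\Gamma$ and $\Ad G$ have the same Zariski closure. By the density theorems of Borel and Malcev, this is automatic if $G$ is semisimple without compact factors or nilpotent.

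\medskip
Furstenberg \cite{F61} constructed a minimal diffeomorphism of the two-torus which is not uniquely ergodic. In the classical homogeneous examples, however, the two properties occur together. This is so for nilflows \cite{AGH}, and for the horocycle flow of a compact hyperbolic surface \cite{He,F73}. In 1972 Furstenberg raised the following question (see \cite{MW}):

\medskip
{\em Let $\Gamma$ be a lattice in a Lie group $G$, and let $H$ be a subgroup of $G$ which acts minimally on $G/\Gamma$. Is the action uniquely ergodic?}

\medskip
Mozes and Weiss \cite{MW} proved that it is when $G$ is a semisimple real algebraic group and $H$ is an algebraic subgroup. For further work see Starkov \cite{St} and the survey \cite{KSS}. Their proof rests on Ratner's measure classification, whereas a general subgroup may contain no unipotent element. If the Zariski closure of $\Ad H$ is semisimple without compact factors, one can use the theorem of Benoist and Quint \cite{BQ} instead. Eskin and Lindenstrauss \cite{EL} extended that theorem to a wider class of random walks. Here we put no condition on the Zariski closure, and $H$ need not be connected, closed or finitely generated.

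Let $\g$ be the Lie algebra of $G$. We call $H$ {\it essentially abelian} if a finite index subgroup of $\Ad H$ is contained in a product $KV$ of commuting closed connected subgroups of $\Aut(\g)$, where
\begin{itemize}
\item $K$ is compact;
\item $V\cong\R^r$ consists of elements with positive eigenvalues, and contains no unipotent element other than the identity.
\end{itemize}
Our first result reduces Furstenberg's question to such groups.

\medskip
\noindent{\bf Theorem A:} {\it Let $\Gamma$ be a Zariski dense lattice in a connected Lie group $G$, and let $H$ be any subgroup acting minimally on $G/\Gamma$. For every ergodic $H$-invariant measure $\mu$ there is a closed connected normal subgroup $N$ such that $N\cap\Gamma$ is a lattice in $N$, $\mu$ is $N$-invariant, and the image of $H$ in $G/N$ is essentially abelian. If $\mu$ is not the Haar measure, then $V$ is non-trivial.

In particular, the action is uniquely ergodic if the identity component of the Zariski closure of $\Ad H$ has no non-trivial character defined over $\R$.}

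\medskip
In semisimple groups most essentially abelian subgroups cannot act minimally. This leads to

\medskip
\noindent{\bf Theorem B:} {\it Let $G$ be a connected semisimple Lie group with finite center and no compact factors. Let $\Gamma$ be a lattice and let $H$ be any subgroup acting minimally on $G/\Gamma$. The action is uniquely ergodic in each of the following cases:
\begin{enumerate}
\item $\Gamma$ is irreducible and $H$ is not essentially abelian;
\item $G$ has real rank at most two;
\item $G=SL_n(\R)$ and $\Gamma=SL_n(\Z)$;
\item $\Ad H$ is algebraic, or consists of semisimple elements.
\end{enumerate}
In general, unique ergodicity can fail only if the image of $H$ in some $G/N$ is essentially abelian, with $\dim V\ge2$ and $V$ not diagonalizable.}

\medskip
The first half of (4) is due to Mozes and Weiss. We do not settle the case in the last sentence of Theorem B; see Question \ref{q1}.

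Furstenberg's question makes sense for every locally compact group. In that generality the answer is no.

\medskip
\noindent{\bf Theorem C:} {\it There are a compactly generated locally compact metrizable group $G$, a cocompact lattice $\Gamma$ and a two-generated subgroup $H$ which acts minimally on $G/\Gamma$ and has continuum many ergodic invariant measures.}

\medskip
To prove Theorem A we follow pairs of nearby points until they drift apart in a unipotent direction. This principle comes from Ratner \cite{Ra}, and was used for non-amenable groups in \cite{BQ,EL}. As in Lindenstrauss's work \cite{Li}, positive entropy supplies the pairs. Since our measures are invariant and not merely stationary, we may choose the group elements freely. We choose a sequence which behaves asymptotically like a sequence of unipotent elements. The resulting argument is short, and it does not use the theorems of \cite{BQ,EL}.

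\medskip
Section 2 contains two consequences of minimality. Theorem A is proved in Sections 3 and 4, Theorem B in Section 5, and Theorem C in Section 6.

\section{Invariant measures of minimal actions}

In Sections 2--4, $G$ is a connected Lie group of dimension $d$, $\Gamma$ is a lattice, $H$ acts minimally on $X=G/\Gamma$, and $\mu$ is an $H$-invariant probability measure.

\subsection{Notation and some lemmas}

Fix a Euclidean norm on $\g$. The corresponding right invariant metric on $G$ induces a metric $\rho$ on $X$. We write $hv$ for $\Ad(h)v$, so that
$$h\exp(v)x=\exp(hv)hx.$$
A vector $v$ is {\it nilpotent} if $\operatorname{ad}v$ is nilpotent. For each compact $C\subset X$ fix $\ep_C\in(0,1)$ such that, for $x\in C$, the map $v\mapsto\exp(v)x$ is a $2$-bi-Lipschitz embedding of the ball of radius $\ep_C$. For $r\le\ep_C$ we can cut $C$ into $O_C(r^{-d})$ Borel {\it $r$-cells}, that is, sets in which any two points differ by $\exp(v)$ with $\|v\|<r$.

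Let $Y$ be the quotient of a connected Lie group with Lie algebra $\f$ by a discrete subgroup. The right invariant vector fields identify each tangent space of $Y$ with $\f$. Let $\Aff(Y)$ be the group of diffeomorphisms with constant derivative in this frame. It is a Lie group acting properly on the frame bundle \cite[Chapters I and II]{Ko}. We will use the following consequence.

\medskip
\noindent$(*)$ {\it A subset of $\Aff(Y)$ is relatively compact if it preserves a non-zero finite measure and its derivatives lie in a compact subset of $GL(\f)$.}

\medskip
\noindent Indeed, a compact set carrying more than half of the mass meets all of its images.

\begin{lem}\label{index}
Every finite index subgroup $H_0$ of $H$ acts minimally.
\end{lem}

\begin{proof}
Finitely many translates of $\overline{H_0x}$ cover $X$, so this set has non-empty interior. The interior is $H_0$-invariant and meets $H_0x$, so it contains $x$. Applying this to each point of $\overline{H_0x}$ shows that $\overline{H_0x}$ is open. Since $X$ is connected, it equals $X$.
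\end{proof}

\begin{lem}\label{tight}
Let a group act linearly on a finite-dimensional real vector space, and let $\tau$ be a finite measure whose translates form a tight family. Then $\tau$-almost every vector has a bounded orbit.
\end{lem}

\begin{proof}
Let $W$ be the span of $\supp\tau$, and suppose that $\|h_n|_W\|\to\infty$. We may assume that $h_n|_W/\|h_n|_W\|$ converges to a non-zero map. Then $\|h_nv\|\to\infty$ off its kernel, hence on a set of positive measure. This contradicts tightness.
\end{proof}

\subsection{Unipotent parts}

Let $\cQ$ be the set of probability measures on $X$ which are invariant and ergodic under $\exp(\R w)$ for some nilpotent $w\ne0$.

\begin{thm}\label{known}
\begin{enumerate}
\item {\rm(Ratner \cite{Ra})} Each $\nu\in\cQ$ is the invariant probability measure on a closed orbit $gL\Gamma/\Gamma$. Here $L$ belongs to a countable family of closed connected subgroups of positive dimension which meet $\Gamma$ in a lattice.
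\item {\rm(Dani--Margulis \cite[Theorem 3.4]{DM})} For such $L$ and $p\in\bigwedge^{\dim L}\Lie L$, the orbit $\Gamma p$ has finite intersection with every bounded set.
\item {\rm(Mozes--Shah \cite{MS})} $\cQ$ is closed in the space of probability measures. If $\nu_i\to\nu$ in $\cQ$, there are $g_i\to e$ with $\supp\nu_i\subset g_i\supp\nu$ for large $i$.
\end{enumerate}
\end{thm}

We say that $\mu$ {\it has a unipotent part} if $\mu\ge\int\nu\,d\sigma(\nu)$ for some non-zero finite measure $\sigma$ on $\cQ$.

\begin{lem}\label{criterion}
Let $\mu=\int\mu_z\,dP(z)$ be an average of probability measures, and let $c>0$. Suppose that for each $\delta>0$, with probability at least $c$, $\mu_z$ is invariant under $\exp(w)$ for some nilpotent $w$ with $0<\|w\|\le\delta$. Then $\mu$ has a unipotent part.
\end{lem}

\begin{proof}
These events decrease as $\delta\to0$. On their intersection the stabilizer of $\mu_z$, being closed, contains $\exp(\R w)$ for a nilpotent unit vector $w$. Choose $w$ measurably and decompose $\mu_z$ into ergodic components.
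\end{proof}

\begin{prop}\label{normal}
Suppose that $\Gamma$ is Zariski dense, and that $\mu$ is ergodic and has a unipotent part. Then $\mu$ is invariant under a non-trivial closed connected normal subgroup $N$ such that $N\cap\Gamma$ is a lattice in $N$.
\end{prop}

\begin{proof}
Let $\cQ_k$ consist of the measures in $\cQ$ with $k$-dimensional support. Take the largest $k$ for which some $\sigma\ne0$ on $\cQ_k$ satisfies $\int\nu\,d\sigma\le\mu$. For $\nu\in\cQ_k$, let $v(\nu)\in\bigwedge^k\g/\pm1$ represent the tangent space of $\supp\nu$, with norm equal to the Riemannian volume of $\supp\nu$. Then $v(g\nu)=gv(\nu)$. By Theorem \ref{known}(3), $v$ is continuous on $\cQ_k$ and $\bigcup_{j\ge k}\cQ_j$ is closed.

The measures $h\sigma$, $h\in H$, have barycenters at most $\mu$, so they form a tight family. Each of their limits also has barycenter at most $\mu$, and is carried by $\cQ_k$ because $k$ is maximal. Hence the measures $hv_*\sigma$ form a tight family. By Lemma \ref{tight}, $Hv(\nu)$ is bounded for $\sigma$-almost every $\nu$.

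Fix such a $\nu$, with support $g_0L\Gamma/\Gamma$, and put $p=g_0^{-1}v(\nu)$. The group $H$ preserves a Euclidean norm on the subspace of vectors with bounded orbit. Thus $Hg_0p$ lies in a sphere $\Sigma$ of this subspace. By Theorem \ref{known}(2), the set
$$\{g\Gamma:\ g\Gamma p\cap\Sigma\ne\emptyset\}$$
is closed. It contains the orbit of $g_0\Gamma$, so it is all of $X$. By Baire's theorem, one of the analytic sets $\{g:g\gamma p\in\Sigma\}$, $\gamma\in\Gamma$, has non-empty interior, and therefore equals $G$. So $Gp$ is bounded and $\Gamma p$ is finite. Zariski density and connectedness give $Gp=\{p\}$. Hence $L$ is normal.

By countability, a set of $\nu$ of positive measure have the same $L=N$. So $\mu$ dominates a non-zero $N$-invariant measure. The supremum of all such measures is invariant under both $N$ and $H$. By ergodicity it is a multiple of $\mu$.
\end{proof}

\subsection{Measures which charge a leaf}

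\begin{prop}\label{proper}
Let $\f\subset\g$ be an $H$-invariant subalgebra and $F$ the corresponding connected Lie subgroup. Suppose that $\mu(Fx)>0$ for some $x$. If $h_n\in H$ and the maps $h_n|_\f$ stay in a compact subset of $GL(\f)$, then $\Ad h_n$ is bounded.
\end{prop}

\begin{proof}
Give $Y=Fx$ its own manifold topology. Since $H$ permutes the $F$-orbits and preserves $\mu$, the stabilizer $H_1$ of $Y$ has finite index. We may assume that $h_n\in H_1$. By $(*)$ we may also assume that $h_n$ converges in $\Aff(Y)$.

Let $J$ be the closure of the image of $H_1$ in $\Aff(Y)$, and let $\mathfrak j$ be its Lie algebra of vector fields. Evaluation at $y\in Y$ gives $e_y\in\Hom(\mathfrak j,\f)$, and
$$e_{hy}=h|_\f\circ e_y\circ\Ad_J(h)^{-1}\qquad(h\in H_1).$$
Apply Lemma \ref{tight} to the image of $\mu|_Y$ under $y\mapsto e_y$. We obtain $y_0\in Y$ and $R$ such that $\|e_y\|\le R$ on $H_1y_0$, and hence on $Jy_0$. Consequently
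$$\rho(\exp(\xi)y,y)\le R\|\xi\|\qquad(\xi\in\mathfrak j,\ y\in Jy_0).$$
By Lemma \ref{index}, $H_1y_0$ is dense in $X$. So, given $\ep>0$, every $h\in H_1$ which is close enough to the identity in $J$ moves each point of $X$ by at most $\ep$.

Fix $x_1\in X$, let $C$ be the closed unit ball around it, and take $\ep=\ep_C/10$. For such an $h$ and $\|v\|\le\ep$, the curve $\exp(t\,hv)hx_1=h\exp(tv)x_1$, $0\le t\le1$, stays within $3\ep$ of $hx_1$. This forces $\|hv\|\le7\ep$, so $\|\Ad h\|\le7$. Apply this to $h_n^{-1}h_m$, with $n$ large and fixed and $m\ge n$.
\end{proof}

\section{The non-amenable case}

The aim of this section is the following result.

\begin{prop}\label{nonamenable}
If the Zariski closure of $\Ad H$ contains a non-compact connected simple Lie group, then $\mu$ has a unipotent part.
\end{prop}

By Lemma \ref{index} we may assume that $\Ad H$ lies in the identity component $M$, for the usual topology, of its Zariski closure. Let $S$ be the normal subgroup of $M$ generated by its non-compact connected simple subgroups. Let $\f\ne\g$ be the subalgebra fixed by $S$, and $F$ the corresponding connected Lie subgroup. The image of $M$ in $GL(\f)$ is a compact extension of a solvable group. In particular it is amenable, and elements of $[H,H]$ have only eigenvalues of modulus one on $\f$.

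We need a standard consequence of the existence of Schottky subgroups in Zariski dense subgroups of simple Lie groups \cite[Section 4]{Be}.

\medskip
\noindent$(**)$ {\it If the Zariski closure of a real linear group contains a non-compact connected simple Lie group, then the group contains a discrete free subgroup of rank two, and an element with an eigenvalue of modulus different from one.}

\subsection{Some useful lemmas}

\begin{lem}\label{return}
Let $\Phi\subset GL_n(\R)$ be a free group of rank two, and let $U$ be the group of unipotent upper triangular matrices. There are $\xi\in GL_n(\R)/U$ and distinct $g_m\in\Phi$ with $g_m\xi\to\xi$.
\end{lem}

\begin{proof}
The Iwasawa decomposition identifies $GL_n(\R)/U$ with $O(n)\times\R^n$. The action has the form $g(k,\alpha)=(g\cdot k,\alpha+\beta(g,k))$ with $\beta$ continuous. Use a product metric. Let $b_1,b_2$ generate $\Phi$, and let $\omega$ be a probability measure on $O(n)$ with $\omega=\frac12(b_1\omega+b_2\omega)$.

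Fix $\delta>0$. Choose $k$ with law $\omega$, and independently choose $h$ uniformly among the $2^m$ positive words of length $m$. Then $h\cdot k$ has law $\omega$. All possible points $h(k,0)$ lie in a set which can be cut into $O(m^n)$ pieces of diameter less than $\delta$. Given $k$, only $O(m^{n+1})$ words land in pieces which receive fewer than $m$ words. So with probability $1-O(m^{n+1}2^{-m})$ there are at least $m$ words $h'$ with $h'(k,0)$ in the same piece as $h(k,0)$. The elements $h'h^{-1}$ move $h(k,0)$, and hence also $(h\cdot k,0)$, by less than $\delta$.

Let $m\to\infty$. For $\omega$-almost every $k$, infinitely many elements of $\Phi$ move $(k,0)$ by less than $\delta$. Now let $\delta\to0$ along a sequence.
\end{proof}

We write $\Ent$ for the entropy of a partition with respect to $\mu$. The next construction is Ma\~n\'e's \cite{Ma}.

\begin{lem}\label{partition}
Let $a\in H$, let $C\subset X$ be compact and let $0<\ep\le\ep_C$. After discarding a null set, there is a partition $\cP$ of finite entropy with the following property. If $x\in C$, and $a^kx$ and $a^ky$ lie in the same atom for $0\le k\le n$, then $y=\exp(v)x$ with $\|a^kv\|\le\ep$ for $0\le k\le n$.
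\end{lem}

\begin{proof}
Let $L\ge2$ bound $\|\Ad a\|$, and let $\tau$ be the first return time to $C$. Take $X\setminus C$ as one atom, and cut each set $\{x\in C:\tau(x)=m\}$ into $O(L^{md})$ sets which are $\ep L^{-m}$-cells. The entropy is finite because $\int_C\tau\,d\mu\le1$.

If $x\in C$ and $y$ lie in one atom, then $y=\exp(v)x$ with $\|a^kv\|\le\ep$ for $k\le\tau(x)$. Since $\ep\le\ep_C$, the vector $a^{\tau(x)}v$ is the unique small displacement between $a^{\tau(x)}x$ and $a^{\tau(x)}y$. So we can repeat the argument at each return.
\end{proof}

A {\it stable coupling} for $a\in H$ consists of an $a$-invariant subspace $W\ne0$ of $\g$ with $a^k|_W\to0$, and a finite measure $\pi$ on $X\times W$ such that
\begin{itemize}
\item the images of $\pi$ under $(x,v)\mapsto x$ and $(x,v)\mapsto\exp(v)x$ are at most $\mu$;
\item the $W$-marginal of $\pi$ is not carried by a proper subspace.
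\end{itemize}
We let $h\in H$ act on such measures through $(x,v)\mapsto(hx,hv)$. The following argument is that of Blanchard, Host and Ruette \cite{BHR}.

\begin{lem}\label{coupling}
If $h_\mu(a)>0$, then $a$ has a stable coupling.
\end{lem}

\begin{proof}
Write $\cR^+=\bigvee_{k\ge1}a^{-k}\cR$. Choose a finite partition $\cR_0$ with $\Ent(\cR_0|\cR_0^+)>c>0$. For partitions $\cR\ge\cR_0$ and $\cP$ of finite entropy, Pinsker's formula gives \cite[\S7]{Ro}
$$\lim_{n\to\infty}\Ent(\cR_0\,|\,\cR^+\vee a^{-n}\cP^+)=\Ent(\cR_0|\cR^+).$$
Let $\cP_j$ be given by Lemma \ref{partition} for compact sets $C_j$ increasing to $X$ and $\ep_j\le\ep_{C_j}$ decreasing to $0$. Choose $n_j$ inductively so that $\cR_j=\cR_{j-1}\vee a^{-n_j}\cP_j$ satisfies $\Ent(\cR_0|\cR_j^+)>c$. Then $\Ent(\cR_0|\bigvee_j\cR_j^+)\ge c$. Hence the relatively independent self-joining of $\mu$ over $\bigvee_j\cR_j^+$ is not carried by the diagonal.

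Let $(x,y)$ be typical for this joining, with $x\in C_i$. The point $x$ returns to $C_i$ infinitely often. For $j\ge i$, the $\cP_j$-names of $x$ and $y$ eventually agree. So $y=\exp(v_j)x$ with $\|a^kv_j\|\le\ep_j$ for large $k$. Comparing at a late return to $C_i$ shows that $v_j=v_i$. Thus $y=\exp(v)x$ with $a^kv\to0$.

Restrict the joining to $x\ne y$, and let $\pi_0$ be its image under $(x,y)\mapsto(x,v)$. Put $\pi=\frac1d\sum_{k=0}^{d-1}a^k\pi_0$, and let $W$ be the span of the support of its second marginal. By the Cayley--Hamilton theorem, $W$ is $a$-invariant.
\end{proof}

\subsection{Positive entropy}

\begin{prop}\label{positive}
If $h_\mu(a)>0$ for some $a\in[H,H]$, then $\mu$ has a unipotent part.
\end{prop}

\begin{proof}
Let $(W,\pi)$ be a stable coupling for $a$, and let $\w$ be the span of $HW$. Since $W\cap\f=0$, the group $S$ acts non-trivially on $\w$. Apply $(**)$ and Lemma \ref{return} to $H|_\w$ to obtain a point $\xi\in GL(\w)/U$. Its stabilizer is a unipotent group. So there is a flag $0=\w_0\subset\w_1\subset\dots\subset\w$ such that $(u-1)\w_i\subset\w_{i-1}$ whenever $u\xi=\xi$.

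Let $R_\delta$ be the set of elements of $H$ which move $\xi$ by less than $\delta$. By continuity,
\begin{equation}\label{semi}
\text{for each }g\in R_\delta\text{ there is }\delta'>0\text{ with }gR_{\delta'}\subset R_\delta.
\end{equation}
Call $(g_m)$ a {\it return sequence} if $g_m\in H$ and $g_m\xi\to\xi$. In that case $g_m|_\w=\theta_mu_m$, where $\theta_m\to1$ and $u_m\xi=\xi$. Let $E\subset\w$ be the subspace of vectors which stay bounded along every return sequence. The free group we used is discrete, so some return sequence is unbounded on $\w$. Hence $E\ne\w$. Replacing $(a,W,\pi)$ by $(hah^{-1},hW,h\pi)$ for a suitable $h\in H$, we may assume that $W\not\subset E$.

\medskip
\noindent{\bf Claim 1:} {\it Every return sequence converges to the identity on $E$.}

\medskip
There are $\delta$ and $L$ with $\|g|_E\|\le L$ for all $g\in R_\delta$. Let $T:E\to\w$ be a limit of a return sequence. By \eqref{semi}, $\|gTv\|\le L\|v\|$ for $g\in R_\delta$ and $v\in E$, so $TE\subset E$. By \eqref{semi} again, such limits are closed under composition. Hence $\|T^n\|\le L$ for all $n\ge1$. But $T-1$ lowers the flag, so $T$ is unipotent. Therefore $T=1$.

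\medskip
Let $\mathcal D\subset\Hom(W,\w)$ be the set of limits of $g_ma^{k_m}|_W$, where $(g_m)$ is a return sequence and $k_m\to\infty$. Note that $\mathcal Da\subset\mathcal D$.

\medskip
\noindent{\bf Claim 2:} {\it There is $A\in\mathcal D$ with $A\ne0$ and $AW\subset E$.}

\medskip
Take a return sequence with $\|g_m|_W\|\to\infty$. Let $k_m\ge0$ be least with $\|g_ma^{k_m}|_W\|\le1$. Then $k_m\to\infty$, and these norms are at least $\|a^{-1}|_W\|^{-1}$ for large $m$. So $\mathcal D$ contains non-zero maps. Among them choose $A$ with $AW\subset\w_i$ and $i$ as small as possible.

Suppose that $AW\not\subset E$. Take a return sequence $g'_m$, equal to $\theta_mu_m$ on $\w$, with $\|g'_mA\|\to\infty$. As before we find $j_m\to\infty$ such that, along a subsequence, $g'_mAa^{j_m}\to A'\ne0$. By \eqref{semi} and a diagonal argument, $A'\in\mathcal D$. Since $Aa^{j_m}\to0$,
$$A'=\lim_m\,(u_m-1)Aa^{j_m}.$$
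So $A'W\subset\w_{i-1}$, contrary to the choice of $i$.

\medskip
\noindent{\bf Claim 3:} {\it There are a conull set $X_0$ and probability measures $\mu_x$ with $\mu=\int\mu_x\,d\mu(x)$, such that
\begin{enumerate}
\item[(a)] if $\phi\in C_c(X)$ and $f(x)=\int\phi\,d\mu_x$, then $f\circ g_m\to f$ in $L^2(\mu)$ for every return sequence;
\item[(b)] if $w\in E$ and $x,\exp(w)x\in X_0$, then $\mu_{\exp(w)x}=\exp(w)\mu_x$.
\end{enumerate}}

\medskip
Let $\mathcal S_\delta$ be the weakly closed convex hull of the operators $f\mapsto f\circ g$, $g\in R_\delta$, on $L^2(\mu)$. Put $\mathcal S=\bigcap_\delta\mathcal S_\delta$. By \eqref{semi}, $\mathcal S$ is a weakly compact convex semigroup of contractions. By the Alaoglu--Birkhoff ergodic theorem, it contains the orthogonal projection $Q$ onto its fixed vectors.

Convex sets of operators have the same weak and strong closures. So there are finitely supported probability measures $\beta_n$ on $R_{1/n}$ whose averaging operators tend to $Q$ strongly. After passing to a subsequence, $\beta_n*\delta_x$ converges to a measure $\mu_x$ for all $x$ in a conull set $X_0$, and $\int\phi\,d\mu_x=Q\phi(x)$. These measures average to $\mu$, so we may assume that they are probability measures.

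Every weak limit of the operators of a return sequence lies in $\mathcal S$. So in (a) we have weak convergence, and hence norm convergence. For (b), use $g\exp(w)x=\exp(gw)gx$ and the fact that $\sup_{g\in R_{1/n}}\|gw-w\|\to0$ by Claim 1.

\medskip
Now let $A\in\mathcal D$ satisfy $AW\subset E$, say $A=\lim h_m|_W$ with $h_m=g_ma^{k_m}$. The images of $\pi$ under $(x,v)\mapsto(h_mx,v)$ form a tight family. Passing to a subsequence, let $\lambda$ be their limit. It has the same $W$-marginal as $\pi$, and its images under $(x,v)\mapsto x$ and $(x,v)\mapsto\exp(Av)x$ are at most $\mu$.

Let $f$ be as in (a), and let $f'\in C_c(X)$ satisfy $\|f-f'\|_1<\eta$. For a function $\psi$ put $\Delta\psi(x,v)=|\psi(x)-\psi(\exp(v)x)|$. Using the bounds on the marginals, we get
\begin{align*}
\int\Delta f(x,Av)\,d\lambda
&\le2\eta+\lim_m\int\Delta f'\,d(h_m\pi)\\
&\le4\eta+\limsup_m\int\Delta(f\circ g_m)\,d(a^{k_m}\pi)\\
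&\le6\eta+\limsup_m\int\Delta f'\,d(a^{k_m}\pi)=6\eta.
\end{align*}
The third inequality uses (a), and the final equality uses $a^k|_W\to0$. Hence $\mu_x=\mu_{\exp(Av)x}$ for $\lambda$-almost every $(x,v)$. By (b), $\mu_x$ is then invariant under $\exp(Av)$. Vectors in $W$ are nilpotent, because an automorphism contracts them. So $Av=\lim h_mv$ is nilpotent too.

By lower semicontinuity and compactness, there is $c>0$ such that $\pi\{Bv\ne0\}\ge2c$ for every non-zero $B\in\Hom(W,\w)$. Take $A$ from Claim 2 and fix $\delta>0$. For large $j$ we have $\pi\{0<\|Aa^jv\|\le\delta\}\ge c$. Applying the preceding argument to $Aa^j$, we obtain the hypothesis of Lemma \ref{criterion}.
\end{proof}

\subsection{Zero entropy}

\begin{prop}\label{zero}
If $h_\mu(a)=0$ for all $a\in[H,H]$, then $\mu(Fx)>0$ for some $x$.
\end{prop}

\begin{proof}
Assume that all $F$-orbits are null. Let $m_x$ be the pull-back of $\mu$ under $v\mapsto\exp(v)x$, defined on small balls around $0$ in $\g$. Then $m_x(\f)=0$, and $m_{hx}(hB)=m_x(B)$ for small sets $B$. Put
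$$B(s,t)=\{v\in\g:\ \dist(v,\f)<e^{-s},\ \|v\|<e^{-t}\}.$$

\medskip
\noindent{\bf Claim:} {\it There are $T_n\to\infty$ with $T_n=o(n)$, and sets $X_n$ with $\mu(X_n)\to1$, such that for $x\in X_n$ the measure $m_x$ is defined on the ball of radius $e^{-T_n/2}$ and
$$m_x(B(3n,3T_n))\ge e^{-DT_n},\qquad D=3d+3.$$}

Let $\g^0(a)$ be the sum of the generalized eigenspaces of $\Ad a$ for eigenvalues of modulus one. The space $\bigcap_{a\in[H,H]}\g^0(a)$ is $H$-invariant. The Zariski closure of $\Ad[H,H]$ contains $S$, so by $(**)$ this space lies in $\f$. Choose finitely many $a_i\in[H,H]$ with $\bigcap_i\g^0(a_i)\subset\f$. There is an integer $\kappa$ such that, for large $n$,
$$\|a_i^{\pm\kappa n}v\|\le1\text{ for all }i\quad\Longrightarrow\quad\dist(v,\f)<e^{-3n}.$$

Fix a compact set $C$. Apply Lemma \ref{partition} to each $a_i^{\pm1}$ with $\ep=\ep_C$, and join the resulting partitions over the times $0,\dots,\kappa n$. This gives a partition $\cR_n(C)$ of entropy $o(n)$. If $x\in C$ and $y$ lie in one of its atoms, then $y=\exp(v)x$ with $\|v\|\le\ep_C$ and $\dist(v,\f)<e^{-3n}$.

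Let $C_n$ increase to $X$ slowly enough. We can then choose $T_n=o(n)$ tending to infinity such that $\Ent\cR_n(C_n)$ and $\log(1/\ep_{C_n})$ are $o(T_n)$, and such that $C_n$ can be cut into at most $e^{(3d+1)T_n}$ sets which are $e^{-3T_n}$-cells. By Markov's inequality, the atoms of $\cR_n(C_n)$ of measure less than $e^{-T_n}$ have total measure $o(1)$. Intersecting the other atoms with the cells gives at most $e^{(3d+2)T_n}$ sets. Let $X_n$ be the union of those which have measure at least $e^{-DT_n}$. This proves the Claim.

\medskip
For $x\in X_n$, $s\in[n,2n]$ and $t\in[T_n,2T_n]$, let $p_{x,s,t}$ be the image in $\PP(\g/\f)$ of the normalized restriction of $m_x$ to $B(s,t)$. Let $p_n$ be the average of these measures, where $x$ is distributed according to $\mu$ on $X_n$ and $s,t$ are uniform. Let $p$ be a weak limit point of $p_n$.

Fix $h\in H$. Put $\eta(h)=\log\max\|h^{\pm1}|_\f\|$ and $b=\log\max\|\Ad h^{\pm1}\|$, and let $\eta>\eta(h)$. Since $T_n=o(n)$, for large $n$ we have
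$$B(s+b,t+\eta)\subset h^{-1}B(s,t)\subset B(s-b,t-\eta).$$
The set $B(s,t)$ lies between the same two sets. Put $\psi_x(s,t)=-\log m_x(B(s,t))$. If $x,hx\in X_n$, it follows that in total variation
$$\|h^{-1}p_{hx,s,t}-p_{x,s,t}\|\le2\big(\psi_x(s+b,t+\eta)-\psi_x(s-b,t-\eta)\big).$$
On the relevant range, $\psi_x$ is increasing in each variable and takes values in $[0,DT_n]$. Change one variable at a time and average over that variable. The integrals telescope, so the average of the right side is at most $4bDT_n/n+4D\eta$. Letting $n\to\infty$ and then $\eta\to\eta(h)$ gives
$$\|h^{-1}p-p\|\le4D\eta(h).$$

Thus $\|hp-h'p\|\le4D\eta(h^{-1}h')$ for all $h,h'\in H$. So $h\mapsto hp$ extends to a continuous $H$-equivariant map on the closure of $H|_\f$ in $GL(\f)$. This closure is amenable. Averaging with an invariant mean, we obtain an $H$-invariant probability measure $q$ on $\PP(\g/\f)$.

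Let $W\subset\g/\f$ be a subspace of least dimension with $q(\PP W)>0$. Distinct translates of $\PP W$ meet in null sets. So the $H$-orbit of $W$ is finite, and $W$ is $M$-invariant. The restriction of $q$ to $\PP W$ gives measure zero to proper subspaces. By Furstenberg's lemma \cite[Lemma 3.2.1]{Zi}, the image of $H$ in $PGL(W)$ is relatively compact. The same holds for $M$, since compact subgroups are algebraic. Hence every non-compact connected simple subgroup of $M$ acts trivially on $W$. By complete reducibility, it acts trivially on the preimage of $W$ in $\g$. This preimage is larger than $\f$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{nonamenable}}

Suppose that $\mu$ has no unipotent part. By Propositions \ref{positive} and \ref{zero}, some $F$-orbit has positive measure. By $(**)$, $\Ad H$ contains a discrete free group of rank two. By Proposition \ref{proper}, its restriction to $\f$ is discrete and has finite, hence trivial, kernel. This is impossible, because the closure of $H|_\f$ is amenable. \qed

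\section{The amenable case}

In this section we complete the proof of Theorem A. Let $\Lambda$ be the closure of $\Ad H$ in $\Aut(\g)$.

\subsection{Polynomial drift}

The next proof applies Ratner's shearing argument to a suspension of the action.

\begin{prop}\label{polynomial}
Suppose that $\mu$ has no unipotent part. Let $U\subset\Aut(\g)$ be a connected unipotent group which is normalized by $\Lambda$ and contained in $C\Lambda$ for some compact set $C$. Then $U$ is trivial.
\end{prop}

\begin{proof}
Let $\f$ be the subalgebra fixed by $U$. It is invariant under the group $\Lambda^+=\overline{U\Lambda}$. The space $\Lambda^+/\Lambda$ is compact, so it carries a $U$-invariant probability measure $m$. Identify it with a relatively compact Borel set $\Omega\subset\Lambda^+$ of representatives. For $u\in U$ and $c\in\Omega$, write $uc=(u\cdot c)\lambda(u,c)$ with $u\cdot c\in\Omega$ and $\lambda(u,c)\in\Lambda$.

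By $(*)$, each element of $\Lambda$ is the derivative of an element of the closure of $H$ in $\Aff(X)$, and this closure preserves $\mu$. Fix $u\in U$, and choose in a Borel way such an element $g(c)$ with derivative $\lambda(u,c)$. Define
$$T(c,x)=(u\cdot c,\ g(c)x),\qquad\phi_v(c,x)=(c,\ \exp(c^{-1}v)x)\quad(v\in\g).$$
Then $T$ preserves $m\times\mu$, and $T\phi_v=\phi_{uv}T$. We regard measures on $\Omega\times X$ as measures on $\overline\Omega\times X$, where $\phi$ is jointly continuous. By Birkhoff's theorem, almost every $z$ is generic for a probability measure $\nu_z$, and these measures average to $m\times\mu$.

If $\nu_z$ is invariant under $\phi_w$ with $w$ nilpotent, then its fibre measure over almost every $c$ is invariant under $\exp(c^{-1}w)$. The fibre measures average to $\mu$. By Lemma \ref{criterion}, for almost every $z$ this does not happen for any small enough nilpotent $w\ne0$. So, given $\eta>0$, there are $\delta>0$ and a compact set $Z\subset\Omega\times X$ of generic points, of measure at least $1-\eta$, such that
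\begin{itemize}
\item $z\mapsto\nu_z$ is continuous on $Z$;
\item $\phi_w\nu_z\ne\nu_z$ whenever $z\in Z$, $w$ is nilpotent and $0<\|w\|\le\delta$.
\end{itemize}
Let $Z_u$ consist of the points of $Z$ whose orbit spends at most a quarter of each time interval $[0,n)$ outside $Z$. By the maximal inequality, its measure is at least $1-5\eta$.

\medskip
\noindent{\bf Claim:} {\it If $v$ is small enough and $z,\phi_vz\in Z_u$, then $uv=v$.}

\medskip
Otherwise take $z_j,\phi_{v_j}z_j\in Z_u$ with $v_j\to0$ and $uv_j\ne v_j$. Let $n_j$ be the first $n\ge0$ with $\|u^nv_j\|>\delta$. Then $n_j\to\infty$. Along a subsequence, the polynomials $t\mapsto u^{tn_j}v_j$ converge uniformly on $[0,1]$ to a non-zero polynomial. So there is $\delta_0>0$ such that $\delta_0\le\|u^nv_j\|\le\delta$ for more than two thirds of the integers $n\in[0,n_j)$. For one of these, say $i_j$, put $w_j=u^{i_j}v_j$. We can choose it so that both $T^{i_j}z_j$ and $T^{i_j}\phi_{v_j}z_j=\phi_{w_j}T^{i_j}z_j$ lie in $Z$.

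Pass to limits $z$ of $T^{i_j}z_j$ and $w$ of $w_j$. Then $z,\phi_wz\in Z$ and $0<\|w\|\le\delta$. The convergence of the polynomials gives $uw=w$. Moreover $w$ is nilpotent, because $\operatorname{ad}w_j$ is conjugate to $\operatorname{ad}v_j$, which tends to $0$. Since $\nu_z$ is constant along orbits and uniformly continuous on $Z$, we have $\nu_z=\nu_{\phi_wz}$. Since $\phi_w$ commutes with $T$, we have $\nu_{\phi_wz}=\phi_w\nu_z$. This contradiction proves the Claim.

\medskip
Choose finitely many $u_i\in U$ whose common fixed space is $\f$. Take $\eta$ so small that $\bigcap_iZ_{u_i}$ has positive measure. Some slice of this set over a point $c\in\Omega$ has positive $\mu$-measure. By the Claim, nearby points in a compact part of the slice differ by an element of $\exp(c^{-1}\f)=\exp\f$. So Proposition \ref{proper} applies to $\f$.

Finally let $u\in U$, and write $u^n=c_n\lambda_n$ with $c_n\in\Omega$ and $\lambda_n\in\Lambda$. On $\f$ we have $\lambda_n=c_n^{-1}$. Approximating $\lambda_n$ by elements of $\Ad H$, we see from Proposition \ref{proper} that $\lambda_n$ is bounded. Hence $u^n$ is bounded, and $u=1$.
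\end{proof}

\begin{prop}\label{abelian}
If $\mu$ has no unipotent part, then $H$ is essentially abelian.
\end{prop}

\begin{proof}
We may assume that $\Lambda$ lies in the identity component $M$ of its Zariski closure. Let $R$ be the radical of $M$ and $R_u$ its unipotent radical, so that $[M,R]\subset R_u$. By Proposition \ref{nonamenable}, $M/R$ is compact.

The group $\Lambda\cap R_u$ is cocompact in its Zariski closure \cite[Chapter II]{Rag}. So it is trivial by Proposition \ref{polynomial}. By Zariski density, $\Lie\Lambda$ is an ideal of $\Lie M$. Therefore
$$[\Lie\Lambda,\Lie R]\subset\Lie\Lambda\cap\Lie R_u=0.$$
In particular the radical of $\Lie\Lambda$ is central in it. Thus $K_1=[\Lambda^\circ,\Lambda^\circ]$ is a compact semisimple normal subgroup of $M$ which commutes with $R$, and $\Lambda^\circ/K_1$ is abelian.

We now use Auslander's theorem \cite[Theorem 8.24]{Rag}: if a closed subgroup of a Lie group has solvable identity component, then so does the closure of its image modulo a closed connected solvable normal subgroup. It shows that the closure of the image of $\Lambda$ in the compact semisimple group $M/K_1R$ is virtually solvable. By Zariski density, $M=K_1R$. Hence $\Lambda=K_1B$ with $B=\Lambda\cap R$. The group $B$ is abelian, since $[B,B]\subset\Lambda\cap R_u$.

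The identity component of the Zariski closure of $B$ is $K_2\times V_0$, where $K_2$ is a compact torus and $V_0$ is a vector group of elements with positive eigenvalues. Let $B_0=B\cap K_2V_0$, and let $V$ be the linear span of the projection of $B_0$ to $V_0$. Then $K_1B_0$ has finite index in $\Lambda$ and lies in $(K_1K_2)V$. The group $V$ commutes with $\Lambda$ and is contained in $C\Lambda$ for a compact set $C$. By Proposition \ref{polynomial}, its subgroup of unipotent elements is trivial.
\end{proof}

\subsection{Proof of Theorem A}

We use induction on $\dim G$. If $\mu$ has no unipotent part, Proposition \ref{abelian} allows us to take $N$ trivial. Otherwise let $N_1$ be given by Proposition \ref{normal}. The image of $\Gamma$ in $G/N_1$ is a Zariski dense lattice, and $H$ acts minimally on $G/N_1\Gamma$. Projection is a $G$-equivariant affine bijection from the $N_1$-invariant probability measures on $X$ to the probability measures on $G/N_1\Gamma$. Apply the inductive hypothesis to the image of $\mu$, and let $N$ be the preimage of the subgroup it provides.

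Suppose that $H$ acts on $\Lie(G/N)$ through a bounded group, as it does when $V$ is trivial. By $(*)$ its closure in $\Aff(G/N\Gamma)$ is compact, and by minimality this closure is transitive. So the image of $\mu$ is the Haar measure, and hence so is $\mu$.

If instead $H$ is unbounded on $\Lie(G/N)$, some element $kv$ of the finite index subgroup has $v\ne1$. Then $v$ has an eigenvalue different from $1$. The determinant on the corresponding joint generalized eigenspace of $V$ is an unbounded real character of that subgroup. It gives a non-trivial character, defined over $\R$, of the identity component of the Zariski closure of $\Ad H$. This proves the last assertion. \qed

\section{The semisimple case}

Here we deduce Theorem B from Theorem A. We first exclude $\dim V=1$. Nested interval constructions of non-dense orbits are well known; compare \cite{Kl}.

\subsection{Non-dense orbits}

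\begin{lem}\label{nondense}
Let $G\ne\{e\}$ be a connected semisimple adjoint group without compact factors, and let $\Gamma$ be a lattice. Let $K,V\subset G$ be as in the definition of an essentially abelian subgroup. If $V$ is diagonalizable or $\dim V=1$, then $KV$ does not act minimally on $G/\Gamma$.
\end{lem}

\begin{proof}
This is clear if $V$ is trivial. If $V$ is non-trivial and diagonalizable, it lies in a Cartan subgroup $C$. By the theorem of Prasad and Raghunathan \cite[Theorem 2.8]{PR}, every Cartan subgroup has a compact orbit $Cx$ in $G/\Gamma$. The compact set $KCx$ contains $KVx$. It is not all of $G/\Gamma$, because it lies in one orbit of the centralizer of $V$, which has smaller dimension.

Now let $V=\{a_t=\exp(t\xi)\}$. The map $\operatorname{ad}\xi$ has real spectrum and trace zero, and is not nilpotent. So it has eigenvectors $w^+$ and $w^-$ with a positive and a negative eigenvalue. They do not lie in $\Lie(KV)$, which commutes with $\xi$. A {\it $w^\pm$-arc of length $r$} is a set $\{\exp(sw^\pm)y:0\le s\le r\}$. Choose $T>0$ such that $a_{\pm T}$ stretches $w^\pm$-arcs by a factor of at least $4$.

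Fix $x_0$. If $KVx_0$ is compact, we are done. Otherwise $Y=\{ka_tx_0:k\in K,\ |t|\le T\}$ is a compact embedded submanifold with boundary, and $w^\pm$ is nowhere tangent to it. For small $r$, each $w^\pm$-arc of length $r$ meets $Y$ at most once. By compactness there is $\ep>0$ such that each of these arcs has a subarc of length $r/4$ at distance at least $2\ep$ from $Y$.

By choosing nested subarcs, we find in any $w^+$-arc a point $y$ with $\dist(a_{jT}y,Y)\ge2\ep$ for all large $j$. In the same way, a $w^-$-arc through $y$ contains a point $z$ with $\dist(a_{-jT}z,Y)\ge2\ep$ for all large $j$. The forward orbits of $y$ and $z$ are asymptotic. Hence $\dist(a_{jT}z,Y)\ge\ep$ for all large $|j|$. So there is a neighborhood $O$ of $x_0$ such that $ka_tz\notin O$ for all $k\in K$ and all large $|t|$. Then $KVz\cap O$ lies in a compact null set, and $KVz$ is not dense.
\end{proof}

\subsection{Proof of Theorem B}

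Suppose that the action is not uniquely ergodic. Apply Theorem A to an ergodic measure other than the Haar measure. We get $N\ne G$. Let $G'$ be the adjoint group of $G/N$, and let $\Gamma'$ and $H'$ be the images of $\Gamma$ and $H$. A finite index subgroup $H'_0$ of $H'$ lies in $KV\subset G'$. We may assume that $V$ is spanned by the projection of $H'_0$. By Lemma \ref{index}, $KV$ acts minimally on $G'/\Gamma'$. By Lemma \ref{nondense}, $\dim V\ge2$ and $V$ is not diagonalizable. This is the last assertion of the theorem. It remains to exclude the four cases.

\smallskip
(1) If $\Gamma$ is irreducible, then $N$ is trivial, so $H$ is essentially abelian.

\smallskip
(2) Since $V$ has no non-trivial unipotent element, its semisimple parts form a split torus of dimension at least two. This torus commutes with the unipotent parts, which are not all trivial. The centralizer of a maximal split torus contains no non-trivial unipotent element. So $G'$ has real rank at least three.

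\smallskip
(3) Here $N$ is trivial. The group $KV$ commutes with the semisimple part of a non-trivial element of $V$. So its preimage in $SL_n(\R)$ lies in a conjugate $gLg^{-1}$, where $L$ is the centralizer of a non-scalar diagonal integer matrix. The $\Gamma$-conjugates of this matrix form a closed discrete set, so $L\Gamma$ is closed. Thus $gL\Gamma/\Gamma$ is a proper closed invariant set, contradicting minimality.

\smallskip
(4) Since $V$ is not diagonalizable, some element of $H'_0$ is not semisimple. If $\Ad H$ were algebraic, a power of the unipotent part of this element would lie in $H'_0$. But $KV$ contains no non-trivial unipotent element. \qed

\section{The locally compact case}

In this section we prove Theorem C by constructing a group of affine maps of a compact abelian group.

\subsection{Weighted affine spaces}

A {\it weighted space} is a finite affine space $A$ over $\F_2$ together with a probability measure $\nu$ which gives each point a positive rational mass. A {\it morphism} is a measure-preserving affine map.

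\begin{lem}\label{cover}
For each weighted space $(A,\nu)$ there are a weighted space $B$ and finitely many morphisms $\pi_j:B\to A$ such that, for every $b\in B$, the points $\pi_j(b)$ cover $A$.
\end{lem}

\begin{proof}
Put $c=\frac12\min_x\nu(x)$ and choose an integer $n>1/c$. Let $O$ be the affine space of vectors $\ep\in\F_2^n$ with $\sum_i\ep_i=1$. The event $\ep_i=1$ has probability $1/2$ for the uniform measure on $O$. It has probability $1/n$ for the uniform measure on the standard basis. For $x\in A$ we have $1/n<c/\nu(x)\le1/2$. So there is a convex combination $\omega_x$ of these two measures, of full support, for which the probability is $c/\nu(x)$.

Give $B=A\times O$ the masses $\nu(x)\omega_x(\ep)$. For a translation vector $t$ of $A$ and $1\le i\le n$, define
$$\pi_{t,i}(x,\ep)=x+\ep_it.$$
The set $\{(x,\ep):\ep_i=1\}$ has mass $c$ for each fixed $x$. Hence the preimage of $x$ has mass $(\nu(x)-c)+c$, and $\pi_{t,i}$ is a morphism. Finally, every $\ep\in O$ has a coordinate $\ep_i=1$. For this $i$, the points $\pi_{t,i}(x,\ep)$ run through $A$ as $t$ varies.
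\end{proof}

\subsection{Proof of Theorem C}

We take a projective Fra\"iss\'e limit, in the sense of Irwin and Solecki \cite{IS}. There are countably many weighted spaces up to isomorphism. Two morphisms $(A_i,\nu_i)\to(A,\nu)$, $i=1,2$, can be amalgamated: give the point $(x_1,x_2)$ of the fibre product lying over $x$ the mass $\nu_1(x_1)\nu_2(x_2)/\nu(x)$.

Start with $A_0=\F_2$ with masses $1/3$ and $2/3$. By repeated amalgamation, build an inverse sequence $A_0\leftarrow A_1\leftarrow\cdots$ such that, for every morphism $B\to A_n$, some bonding map $A_m\to A_n$ factors through it. Let $(K,\mu)$ be the inverse limit, with projections $p_n:K\to A_n$. Morphisms from $K$ are required to be continuous, so each of them factors through some $p_n$. Amalgamating once more, we obtain:

\medskip
{\it Every morphism $K\to A$ lifts through every morphism $B\to A$.}

\medskip
Let $\pi,\pi':K\to A$ be morphisms. Use the lifting property alternately on the two sides. This gives an inverse sequence $A\leftarrow B_1\leftarrow B_2\leftarrow\cdots$ and compatible lifts $\pi_j,\pi'_j:K\to B_j$, where $\pi_j$ for odd $j$ and $\pi'_j$ for even $j$ are projections $p_{n_j}$ with $n_j\to\infty$. Both families identify $K$ with $\varprojlim B_j$. Hence $\pi'=\pi\circ h$ for some $\mu$-preserving affine homeomorphism $h$ of $K$.

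Now apply Lemma \ref{cover} to $A_n$. By the lifting property there is a morphism $\theta:K\to B$. Each $\pi_j\circ\theta$ equals $p_n\circ h_{n,j}$ for a $\mu$-preserving affine homeomorphism $h_{n,j}$. So for every $x\in K$, the points $p_n(h_{n,j}x)$ cover $A_n$. Therefore the countable group $H_0$ generated by all the $h_{n,j}$ acts minimally on $K$.

Choose an origin, so that $K$ becomes a compact abelian group. The group $H_0$ preserves both $\mu$ and the Haar measure $m$. These measures differ, since they have different images in $A_0$.

Finally let $X=K^\Z$, and let $\sigma$ be the shift. Choose a sequence $(f_i)_{i\in\Z}$ in $H_0$ which contains every finite word over $H_0$, and define $f((x_i))=(f_ix_i)$. On any finite set of coordinates, the conjugates $\sigma^jf\sigma^{-j}$ realize every tuple of elements of $H_0$. So $H=\langle\sigma,f\rangle$ acts minimally on $X$. The measures
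$$\big(t\mu+(1-t)m\big)^{\otimes\Z},\qquad0\le t\le1,$$
are distinct and $H$-invariant, and they are already ergodic for $\sigma$.

Let $\Gamma$ be the discrete group generated by the linear parts of $\sigma$ and $f$, and put $G=X\rtimes\Gamma$. Then $G$ is compactly generated, $\Gamma$ is a cocompact lattice, $H\subset G$ and $G/\Gamma=X$. \qed

\subsection{Some open questions}

The following is a basic instance of the case left open by Theorem B. Write $a_s=\operatorname{diag}(e^s,e^{-s})$, and let $u_s$ be the upper triangular unipotent matrix with off-diagonal entry $s$.

\begin{ques}\label{q1}
Let $\Gamma$ be an irreducible cocompact lattice in $SL_2(\R)^3$, and let $H=\{(a_s,a_t,u_s):s,t\in\R\}$. Is the action of $H$ minimal? If so, is it uniquely ergodic?
\end{ques}

Zariski density of $\Gamma$ entered the proof of Theorem A only to make the subgroup in Proposition \ref{normal} normal.

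\begin{ques}
Does Theorem A have an analogue for lattices which are not Zariski dense?
\end{ques}

The group in Theorem C is totally disconnected, and its construction uses torsion.

\begin{ques}
Is there a minimal but not uniquely ergodic subgroup action on $G/\Gamma$, where $G$ is a simple algebraic group over a local field of positive characteristic?
\end{ques}

\end{document}
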